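\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Universality of the Riesz projection]{Universality of the Riesz projection \\ on the infinite polytorus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How are the range and the kernel of the Riesz projection on the infinite polytorus related? We show that orthogonality is the only constraint. After a measure preserving change of variables and multiplication by one unimodular function, any two mutually orthogonal finite families of bounded functions can be placed arbitrarily close to the range and the kernel, respectively. This gives the exact norm of the Riesz projection between any two rearrangement invariant spaces. We also prove that every finite-dimensional subspace of $L^p$ is almost contractively complemented in $H^p(\T^\infty)$, and that every operator of Fourier type $2$ factors through a Hilbert space.
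\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Write $\T^\infty$ for the product of countably many unit circles. Compact groups will always carry their normalized Haar measure, and functions on $\T^d$ will be regarded as functions on $\T^\infty$ when convenient. The spectrum $\spec f$ of an integrable function is the set of multi-indices $\alpha$ for which $\widehat f(\alpha)\neq0$. The Riesz projection
\[Pf(z)=\sum_{\alpha\geq0}\widehat f(\alpha)z^\alpha\]
discards every multi-index with a negative entry, and the Hardy space $H^p(\T^\infty)$ consists of the functions in $L^p(\T^\infty)$ whose spectrum contains no such multi-index.

Marzo and Seip \cite{MS11} asked if $P$ maps $L^q$ to $L^p$ for some $2<p<q$. Brevig \cite{Brevig19} excluded a range of exponents by computing the dual norms of linear functions, and Konyagin, Queff\'elec, Saksman and Seip \cite{KQSS22} subsequently excluded them all. Behind this work lie two broader problems \cite[Problems~2.8 and~3.1]{SS16}, namely to understand the duals of the spaces $H^p(\T^\infty)$ and the space $P(L^\infty(\T^\infty))$. Instead of testing one inequality at a time, we ask the following.

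\begin{question}
The functions $Pf$ and $f-Pf$ are orthogonal. What else can be said about their joint distribution?
\end{question}

Up to a common phase and an arbitrarily small error the answer is nothing, even when several functions are considered at once. To state this, we say that a \emph{lift} from a probability space $\Omega$ to a probability space $\Omega'$ is an operator
\[Jf=w\cdot(f\circ\pi),\]
where $\pi\colon\Omega'\to\Omega$ is measure preserving and $w$ is a unimodular function on $\Omega'$. (Our probability spaces are standard and our scalars are complex.) Lifts preserve inner products and the distribution of $|f|$, and a composition of lifts is a lift.

\begin{theorem}\label{thm:main}
Let $f_1,\ldots,f_n$ be bounded orthonormal functions on a probability space and let $0\leq k\leq n$. For every $1\leq p<\infty$ and $\varepsilon>0$ there are a lift $J$ to some $\T^d$ and trigonometric polynomials $F_1,\ldots,F_n$ on $\T^d$ such that
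\[\|Jf_j-F_j\|_p<\varepsilon\qquad\text{and}\qquad PF_j=\begin{cases}F_j&\text{if } j\leq k,\\ 0&\text{if } j>k.\end{cases}\]
\end{theorem}

Thus $P$ contains an approximate copy of every orthogonal projection on a finite probability space. The closest earlier result is in \cite[Sec.~2]{KQSS22}, where it is shown that $P$ contains the Fourier projections onto the lattice points of convex polytopes. Theorem~\ref{thm:main} requires neither convexity nor translation invariance.

Our first application concerns rearrangement invariant Banach function spaces $X$ and $Y$ on $\T^\infty$, in the sense of \cite{BS88}. Let $X'$ be the associate space of $X$, and let $\|P\|_{X,Y}$ be the least $C\leq\infty$ such that $\|P\psi\|_Y\leq C\|\psi\|_X$ for all bounded $\psi$.

\begin{theorem}\label{thm:norm}
For all such $X$ and $Y$,
\begin{equation}\label{eq:norm}
\|P\|_{X,Y}=\sup_{0\neq\varphi\in L^\infty}\frac{\|\varphi\|_Y\|\varphi\|_{X'}}{\|\varphi\|_2^2}.
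\end{equation}
This quantity is finite if and only if $X\subset L^2\subset Y$.
\end{theorem}

For $X=L^q$ and $Y=L^p$, the lower bound behind \cite[Thm.~3]{Brevig19} is the quotient in \eqref{eq:norm} for a complex Gaussian $\varphi$, which arises there as a limit of linear functions. Theorem~\ref{thm:norm} says that every distribution may be used in place of the Gaussian, and that the resulting bound is exact. The theorem of \cite{KQSS22} is a special case. By the closed graph theorem, we also see that a rearrangement invariant space containing $(H^1(\T^\infty))^\ast=P(L^\infty(\T^\infty))$ must contain all of $L^2$.

We turn next to duality. For Banach spaces $E$ and $Z$, let $\lambda(E,Z)$ be the infimum of $\|S\|\|Q\|$ over all operators $S\colon E\to Z$ and $Q\colon Z\to E$ such that $QS$ is the identity.

\begin{theorem}\label{thm:complemented}
Let $1\leq p<\infty$. Then $\lambda(E,H^p(\T^\infty))=1$ for every non-zero finite-dimensional subspace $E$ of $L^p$.
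\end{theorem}

Taking adjoints, we find that $(H^p(\T^\infty))^\ast$ contains almost isometric and almost contractively complemented copies of all the spaces $E^\ast$. In this sense, a description of the dual of $H^p(\T^\infty)$ must encompass the dual of every finite-dimensional subspace of $L^p$. It is known that the natural pairing does not identify $(H^p(\T^\infty))^\ast$ with the Hardy space of conjugate exponent when $p\neq2$ (see \cite[Sec.~3]{SS09}). We can now rule out every other pairing.

\begin{corollary}\label{cor:dual}
Let $1\leq p,q<\infty$. The spaces $(H^p(\T^\infty))^\ast$ and $H^q(\T^\infty)$ are isomorphic if and only if $p=q=2$.
\end{corollary}

\begin{remark}
Ma, Lu and Zu \cite{MLZ26} recently proved that $H^p(\T^\infty)$ fails to have local unconditional structure when $1\leq p<\infty$ and $p\neq2$, thereby answering the questions on unconditional bases in \cite{AOS14,SS16}. Theorem~\ref{thm:complemented} contains this result. If $H^p(\T^\infty)$ had local unconditional structure, then the finite-dimensional subspaces of $L^p$ would have it with a uniform constant, and hence so would every subspace of $L^p$. This is false for $p\neq2$ by \cite{KT02}.
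\end{remark}

The first half of the proof of Theorem~\ref{thm:main} also has a consequence outside the theory of Hardy spaces. An operator $T\colon X\to Y$ between Banach spaces has \emph{Fourier type $2$} if there is a constant $C$ such that
\begin{equation}\label{eq:type}
\bigg(\sum_j\|Tx_j\|^2\bigg)^{1/2}\leq C\,\bigg\|\sum_j x_jz^j\bigg\|_{L^2(\T;X)}
\end{equation}
for all finite sequences $(x_j)$ in $X$. Kwapie\'n \cite{Kwapien72} proved that the identity of $X$ has this property only if $X$ is isomorphic to a Hilbert space. Whether the analogous statement holds for operators is a long-standing question (see \cite{Hinrichs01}, and \cite{PW98} for background), and we know of no earlier answer. Let $\gamma_2(T)$ be the infimum of $\|A\|\|B\|$ over all factorizations $T=BA$ through a Hilbert space.

\begin{theorem}\label{thm:type}
An operator $T$ has Fourier type $2$ if and only if it factors through a Hilbert space. The best constant in \eqref{eq:type} is $\gamma_2(T)$.
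\end{theorem}

The proof of Theorem~\ref{thm:main} has two steps. We first lift an arbitrary orthonormal system to one whose spectra are almost disjoint. We then move any chosen finite set of frequencies into the range of $P$ and a second such set into its kernel. The first step was suggested by the swap test of quantum information theory, in the many-copy form of \cite{CDMKJ18}, and the scaling in the second is that of the quantum Zeno effect \cite{MS77}. No results from that literature are used. The dimension $d$ we obtain is very large, so the method says little about the critical exponents of $P$ in a fixed dimension, for which we refer to \cite{BLS24,FL26}.

Three sections follow. Section~\ref{sec:spectra} contains the first step and the proof of Theorem~\ref{thm:type}. In Section~\ref{sec:riesz} we carry out the second step and deduce Theorems~\ref{thm:main} and~\ref{thm:norm}. Theorem~\ref{thm:complemented} and Corollary~\ref{cor:dual} are proved in Section~\ref{sec:duality}.

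\section{Orthonormal systems and disjoint spectra}\label{sec:spectra}
Our construction uses the members of an orthonormal system as weights in lifts, so we need them to be unimodular. The following lemma arranges this.

\begin{lemma}\label{lem:unimodular}
Let $f_1,\ldots,f_n$ be bounded orthonormal functions on $\Omega$. There are an integer $K$, a finite probability space $\Sigma$ and an orthonormal system of unimodular functions $u_{j,a}$ on $\Omega\times\Sigma$, with $1\leq j\leq n$ and $1\leq a\leq K$, such that
\begin{equation}\label{eq:average}
f_j(\omega)=\frac{1}{\sqrt K}\sum_{a=1}^K u_{j,a}(\omega,\sigma)\qquad\text{for all }\sigma\in\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
Choose an even integer $K\geq\max_j\|f_j\|_\infty^2$ and write $f_j=\sqrt K e^{i\alpha_j}\cos\beta_j$ with $\alpha_j$ and $\beta_j$ real and measurable. The functions
\[v_{j,a}=\exp\big(i\alpha_j+i(-1)^a\beta_j\big)\]
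satisfy $v_{j,1}+\cdots+v_{j,K}=\sqrt Kf_j$. Let $\Sigma$ be the set of $n$-tuples $\sigma=(\sigma_1,\ldots,\sigma_n)$ of permutations of $\{1,\ldots,K\}$ with the uniform measure, and put $u_{j,a}(\omega,\sigma)=v_{j,\sigma_j(a)}(\omega)$. Then \eqref{eq:average} holds.

The mean of $u_{j,a}$ over $\sigma_j$ is $f_j/\sqrt K$. Since the permutations are independent, we get $\langle u_{i,a},u_{j,b}\rangle=\langle f_i,f_j\rangle/K=0$ for $i\neq j$. For fixed $j$, the number $c=\langle u_{j,a},u_{j,b}\rangle$ is the same for all $a\neq b$ by symmetry. Taking norms in \eqref{eq:average} gives $1=1+(K-1)c$, so $c=0$.
\end{proof}

The next lemma is the heart of the paper.

\begin{lemma}\label{lem:separation}
Let $f_1,\ldots,f_n$ be bounded orthonormal functions on a probability space, let $2\leq p<\infty$ and let $\varepsilon>0$. There are a lift $J$ to some $\T^d$ and trigonometric polynomials $F_1,\ldots,F_n$ on $\T^d$ such that $\|Jf_j-F_j\|_p<\varepsilon$ for every $j$ and
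\begin{equation}\label{eq:disjoint}
\big(\spec Jf_i\cup\spec F_i\big)\cap\spec F_j=\emptyset\qquad\text{whenever }i<j.
\end{equation}
In particular, the polynomials $F_j$ have pairwise disjoint spectra.
\end{lemma}

\begin{proof}
It is enough to consider unimodular functions. Indeed, if the result holds for the lexicographically ordered system $(u_{j,a})$ of Lemma~\ref{lem:unimodular}, with error $\varepsilon/\sqrt K$ and polynomials $F_{j,a}$, then we may take $F_j=K^{-1/2}\sum_aF_{j,a}$.

Assume therefore that $|f_j|=1$. We prove by induction on $m=0,1,\ldots,n$ that the lemma holds for every $\varepsilon>0$ if \eqref{eq:disjoint} is only required for $i\leq m$. For $m=0$, take any measure preserving map $\pi$ from $\T$ to the given space and approximate the functions $f_j\circ\pi$ by trigonometric polynomials.

Let $m\geq1$ and $\varepsilon>0$ be given. Choose first an integer $M$ and then $\eta>0$ so that
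\begin{equation}\label{eq:parameters}
M^{-1/p}<\frac{\varepsilon}{2}\qquad\text{and}\qquad M\big((1+\eta)^{M+1}-1\big)<\frac{\varepsilon}{2}.
\end{equation}
Let $J$ and $F_1,\ldots,F_n$ be given by the case $m-1$ with error $\eta$. The functions $g_j=Jf_j$ are unimodular and orthonormal on $\T^d$. Divide $\T$ into arcs $I_1,\ldots,I_M$ of equal length. For a function $g$ on $\T^d$ and a point $(x_1,\ldots,x_M,t)$ in $(\T^d)^M\times\T$, set
\[J_1g(x,t)=g(x_a)\prod_{b\neq a}g_m(x_b)\qquad\text{if }t\in I_a.\]
The map sending $(x,t)$ to $x_a$ when $t\in I_a$ is measure preserving, and the product is unimodular. Hence $J_1$ is a lift.

The point is that $J_1g_m(x,t)=\prod_bg_m(x_b)$ does not depend on $t$, while for $j\neq m$ the mean of $J_1g_j$ over $t$ is small. This mean equals
\[\frac1M\sum_{a=1}^Mg_j(x_a)\prod_{b\neq a}g_m(x_b)=\bigg(\prod_{b=1}^Mg_m(x_b)\bigg)\frac1M\sum_{a=1}^Mg_j(x_a)\overline{g_m(x_a)}.\]
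The terms in the last sum are independent and unimodular, and they have integral $\langle g_j,g_m\rangle=0$. The mean is therefore bounded by $1$ and has $L^2$ norm $M^{-1/2}$, so its $L^p$ norm is at most $M^{-1/p}$. In other words,
\begin{equation}\label{eq:meanremoved}
\bigg\|J_1g_j-\sum_{a=1}^M\Big(\mathbf{1}_{I_a}(t)-\frac1M\Big)g_j(x_a)\prod_{b\neq a}g_m(x_b)\bigg\|_p\leq M^{-1/p}\qquad\text{for }j\neq m.
\end{equation}
Choose trigonometric polynomials $h_a$ on $\T$ of mean zero with $\|h_a-(\mathbf{1}_{I_a}-1/M)\|_p<\eta$, and define
\[F_m'=\prod_{b=1}^MF_m(x_b),\qquad F_j'=\sum_{a=1}^Mh_a(t)F_j(x_a)\prod_{b\neq a}F_m(x_b)\quad\text{for }j\neq m.\]
The $L^p$ norm is multiplicative on functions of separate variables. If at most $M+1$ such factors of norm at most $1$ are each changed by at most $\eta$, then their product changes by at most $(1+\eta)^{M+1}-1$. By \eqref{eq:parameters} and \eqref{eq:meanremoved}, we get $\|J_1Jf_j-F_j'\|_p<\varepsilon$ for every $j$.

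It remains to check \eqref{eq:disjoint} for the lift $J_1J$ and the polynomials $F_j'$ when $i\leq m$ and $i<j$. Write frequencies as $(\xi_1,\ldots,\xi_M,\tau)$ with $\xi_a$ in $\Z^d$ and $\tau$ in $\Z$. If $i=m$, then $\tau=0$ on the spectra of $J_1g_m$ and $F_m'$, while $\tau\neq0$ on the spectrum of $F_j'$. Suppose that $i<m$. Every frequency of $J_1g_i$ or $F_i'$ has at least one component $\xi_a$ in $\spec g_i\cup\spec F_i$. Every frequency of $F_j'$ has all its components $\xi_a$ in $\spec F_j\cup\spec F_m$. These two sets are disjoint by the induction hypothesis, since both $j$ and $m$ exceed $i$.
\end{proof}

We will use the following criterion, which goes back to Lindenstrauss and Pe\l czy\'nski (see \cite[Thm.~2.4]{Pisier86}). An operator $T\colon X\to Y$ satisfies $\gamma_2(T)\leq C$ if and only if
\begin{equation}\label{eq:criterion}
\sum_{i=1}^n\bigg\|\sum_{j=1}^na_{ij}Tx_j\bigg\|^2\leq C^2\sum_{j=1}^n\|x_j\|^2
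\end{equation}
for every $n$, every unitary matrix $(a_{ij})$ and all $x_1,\ldots,x_n$ in $X$.

\begin{proof}[Proof of Theorem~\ref{thm:type}]
By Parseval's identity, \eqref{eq:type} holds with $C=\gamma_2(T)$. Suppose conversely that \eqref{eq:type} holds. Then it holds with the same constant on $\T^d$. To see this, let $\Phi$ be an $X$-valued trigonometric polynomial on $\T^d$ and choose $\nu$ in $\Z^d$ such that $\xi\mapsto\nu\cdot\xi$ is injective on $\spec\Phi$. Apply \eqref{eq:type} to $t\mapsto\Phi(z_1t^{\nu_1},\ldots,z_dt^{\nu_d})$, square, and integrate over $z$.

Let $(a_{ij})$ and $x_1,\ldots,x_n$ be as in \eqref{eq:criterion} and put $y_i=\sum_ja_{ij}x_j$. The functions $f_i(\omega)=\sqrt n\,\overline{a_{i\omega}}$ are orthonormal on $\{1,\ldots,n\}$ with the uniform measure, and $\sum_if_i(\omega)y_i=\sqrt n\,x_\omega$. Take $J$ and $F_i$ from Lemma~\ref{lem:separation} with $p=2$, and set $\Phi=\sum_iF_iy_i$. Since lifts also preserve vector-valued norms,
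\[\|\Phi\|_{L^2(\T^d;X)}\leq\bigg(\sum_j\|x_j\|^2\bigg)^{1/2}+\varepsilon\sum_i\|y_i\|.\]
Since the polynomials $F_i$ have disjoint spectra,
\[\sum_\xi\|T\widehat\Phi(\xi)\|^2=\sum_i\|F_i\|_2^2\,\|Ty_i\|^2\geq(1-\varepsilon)^2\sum_i\|Ty_i\|^2.\]
We obtain \eqref{eq:criterion} on letting $\varepsilon\to0$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:separation} works verbatim for the Cantor group, with sets of equal measure in place of arcs. Hence Theorem~\ref{thm:type} holds for the Walsh system as well. Hinrichs \cite{Hinrichs01} showed that the natural finite gradations of the two norms in Theorem~\ref{thm:type} are not uniformly equivalent. There is no conflict, because we use far more than $n$ frequencies to represent $n$ functions.
\end{remark}

\section{From disjoint spectra to the Riesz projection}\label{sec:riesz}
If $f$ and $g$ depend on separate variables, then $P(fg)=Pf\cdot Pg$. As in \cite{MS11,Brevig19}, we use this to amplify a small effect. Here we must do so for all the terms of a geometric progression $WU^n$ at once, since these are the functions that a lift can produce from characters.

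\begin{lemma}\label{lem:progression}
Let $A$ and $B$ be disjoint finite subsets of $\Z$, let $2\leq p<\infty$ and let $\varepsilon>0$. There are unimodular functions $U$ and $W$ on some $\T^L$ and trigonometric polynomials $G_n$ on $\T^L$, for $n$ in $A\cup B$, such that
\[\|WU^n-G_n\|_p<\varepsilon\qquad\text{and}\qquad PG_n=\begin{cases}G_n&\text{if }n\in A,\\0&\text{if }n\in B.\end{cases}\]
\end{lemma}

\begin{proof}
After enlarging $A$ if necessary, we may assume that it has $m\geq1$ elements. There are real numbers $a_0=1,a_1,\ldots,a_m$ for which the polynomial identity
\[R(n):=\frac1{m!}\prod_{k\in A}(n-k)=\sum_{j=0}^ma_{m-j}\binom nj\]
holds. Set $a(\zeta)=\sum_{j=0}^ma_j\zeta^j$ and $b_n(\zeta)=a(\zeta)(1+\zeta)^n$. Each $b_n$ is analytic near the origin with $b_n(0)=1$, and its coefficient of $\zeta^m$ is $R(n)$. For small $\delta>0$, the functions
\[u(z)=\frac{1+\delta\overline z}{1+\delta z},\qquad w(z)=z^{m-1}\frac{a(\delta\overline z)}{a(\delta z)},\qquad \psi_n(z)=w(z)u(z)^n=z^{m-1}\frac{b_n(\delta\overline z)}{b_n(\delta z)}\]
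are unimodular on $\T$ and have absolutely convergent Fourier series.

Let $e_n=\psi_n-P\psi_n$, where from now on $n$ is in $A\cup B$. In the expansion of $b_n(\delta\overline z)$, the terms of degree less than $m$ contribute an analytic function to $\psi_n$. Moreover, $1/b_n(\delta z)=1+O(\delta)$. It follows that
\[e_n(z)=R(n)\delta^m\overline z+O(\delta^{m+1})\qquad\text{as }\delta\to0,\]
where the errors are measured by the sum of the moduli of the Fourier coefficients. In particular, $\|e_n\|_\infty\leq1$ for small $\delta$. Put $\sigma_n=\|e_n\|_2^2$ and $L=\lceil\delta^{-2m-1}\rceil$. Since $R$ vanishes precisely on $A$, we find that as $\delta\to0$,
\begin{equation}\label{eq:scales}
L\sigma_n\to0\quad\text{for }n\in A\qquad\text{and}\qquad L\sigma_n\to\infty\quad\text{for }n\in B.
\end{equation}

For each $r\geq2$, Taylor's formula gives a constant $C_r\geq1$ such that $|1-\zeta|^r\leq1-r\operatorname{Re}\zeta+C_r|\zeta|^2$ whenever $|\zeta|\leq1$. We apply this to $\zeta=s\overline{\psi_n}e_n$ with $0\leq s\leq1$. Since $|\psi_n|=1$ and $\langle e_n,\psi_n\rangle=\sigma_n$, integration yields
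\begin{equation}\label{eq:taylor}
\|\psi_n-se_n\|_r^r\leq1-rs\sigma_n+C_rs^2\sigma_n.
\end{equation}
Now define
\[U(z)=\prod_{l=1}^Lu(z_l),\qquad W(z)=\prod_{l=1}^Lw(z_l),\qquad \Psi_n(z)=W(z)U(z)^n=\prod_{l=1}^L\psi_n(z_l).\]

Suppose that $n$ is in $A$. Since $P\Psi_n(z)=\prod_l(\psi_n-e_n)(z_l)$, orthogonality and \eqref{eq:taylor} with $s=1$ and $r=2p$ give
\[\|\Psi_n-P\Psi_n\|_2^2=1-(1-\sigma_n)^L\leq L\sigma_n\qquad\text{and}\qquad\|P\Psi_n\|_{2p}^{2p}\leq\exp(C_{2p}L\sigma_n).\]
By \eqref{eq:scales}, the function $\Psi_n-P\Psi_n$ tends to zero in $L^2$ and stays bounded in $L^{2p}$. Hence it tends to zero in $L^p$ by H\"older's inequality.

Suppose next that $n$ is in $B$. Take $s=1/C_p$ and set $\Theta_n(z)=\prod_l(\psi_n-se_n)(z_l)$. Since $Pe_n=0$, we have $P(\Psi_n-\Theta_n)=0$. By \eqref{eq:taylor} with $r=p$ and \eqref{eq:scales},
\[\|\Theta_n\|_p^p\leq(1-s\sigma_n)^L\leq\exp(-sL\sigma_n)\to0.\]

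To finish, fix a sufficiently small $\delta$. Let $G_n$ be a sufficiently long partial sum of the absolutely convergent Fourier series of $P\Psi_n$ if $n$ is in $A$, and of $\Psi_n-\Theta_n$ if $n$ is in $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $p\geq2$. Lemma~\ref{lem:separation} provides a lift $J_0$ to some $\T^d$ and trigonometric polynomials $H_j$ with disjoint spectra such that $\|J_0f_j-H_j\|_p<\varepsilon/2$. Let $\Lambda$ be the union of these spectra. Choose $\nu$ and $\beta$ in $\Z^d$ such that $\xi\mapsto\nu\cdot\xi$ is injective on $\Lambda$ and $\xi+\beta\geq0$ for every $\xi$ in $\Lambda$. The sets
\[A=\bigcup_{j\leq k}\{\nu\cdot\xi:\xi\in\spec H_j\}\qquad\text{and}\qquad B=\bigcup_{j>k}\{\nu\cdot\xi:\xi\in\spec H_j\}\]
are disjoint. Apply Lemma~\ref{lem:progression} to them with an error $\eta>0$ so small that $\eta\sum_\xi|\widehat{H_j}(\xi)|<\varepsilon/2$ for every $j$. For $(x,z)$ in $\T^d\times\T^L$, put
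\[J_1g(x,z)=x^\beta\,W(z)\,g\big(x_1U(z)^{\nu_1},\ldots,x_dU(z)^{\nu_d}\big).\]
For each fixed $z$ the argument of $g$ is a rotation of $x$, so $J_1$ is a lift. It sends $x^\xi$ to $x^{\xi+\beta}WU^{\nu\cdot\xi}$. Consequently, the polynomials
\[F_j(x,z)=\sum_\xi\widehat{H_j}(\xi)\,x^{\xi+\beta}\,G_{\nu\cdot\xi}(z)\]
satisfy $\|J_1H_j-F_j\|_p<\varepsilon/2$. Every term of $F_j$ is fixed by $P$ if $j\leq k$ and annihilated by $P$ if $j>k$. The lift $J=J_1J_0$ is as required.
\end{proof}

In the next proof we use three standard facts from \cite[Ch.~1]{BS88}: the norm of $X'$ can be computed by testing against bounded functions, $X''=X$ isometrically, and inclusions between Banach function spaces are continuous.

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $\kappa$ be the supremum in \eqref{eq:norm}. Take bounded functions $\varphi$, $\psi$ and $\chi$ with $\|\varphi\|_2=1$, $\|\psi\|_X\leq1$ and $\|\chi\|_{Y'}\leq1$. Write $\psi=\langle\psi,\varphi\rangle\varphi+h$, so that $h$ is bounded and orthogonal to $\varphi$. We apply Theorem~\ref{thm:main} with $k=1$ to $\varphi$ and $h/\|h\|_2$, omitting the latter if $h=0$. As $P$ is a contraction on $L^2$, we obtain for every $\varepsilon>0$ a lift $J$ with
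\begin{equation}\label{eq:rankone}
\big\|PJ\psi-\langle\psi,\varphi\rangle J\varphi\big\|_2<\varepsilon.
\end{equation}
Since $\|J\psi\|_X\leq1$ and $\|J\chi\|_{Y'}\leq1$, it follows that
\[\|P\|_{X,Y}\geq|\langle PJ\psi,J\chi\rangle|\geq|\langle\psi,\varphi\rangle|\,|\langle\varphi,\chi\rangle|-\varepsilon\|\chi\|_2.\]
Letting $\varepsilon\to0$ and taking the supremum over $\psi$, $\chi$ and $\varphi$, we get $\|P\|_{X,Y}\geq\kappa$.

Suppose now that $\kappa<\infty$. If $\varphi$ is bounded and $\|\varphi\|_2=1$, then testing with $1+|\varphi|$ shows that $\|\varphi\|_Y\|1\|_{X'}\leq4\kappa$ and $\|1\|_Y\|\varphi\|_{X'}\leq4\kappa$. Hence $L^2$ is continuously included in $Y$ and in $X'$, and the second inclusion means that $X\subset L^2$. By density, $\|\varphi\|_Y\|\varphi\|_{X'}\leq\kappa\|\varphi\|_2^2$ for every $\varphi$ in $L^2$. For $\varphi=P\psi$ we also have
\[\|\varphi\|_2^2=\langle\psi,\varphi\rangle\leq\|\psi\|_X\|\varphi\|_{X'},\]
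and therefore $\|P\psi\|_Y\leq\kappa\|\psi\|_X$. This proves \eqref{eq:norm}. Finally, if $X\subset L^2\subset Y$, then $\|P\|_{X,Y}$ is finite because $P$ is bounded on $L^2$.
\end{proof}

\begin{remark}
If $\|\psi\|_\infty\leq1$, then $\|P\psi\|_2^2\leq\|P\psi\|_1$. This is the only restriction on the distribution of $|P\psi|$ that is stable under approximation. Indeed, let $\varphi\geq0$ be a non-zero bounded function with $\|\varphi\|_2^2\leq\|\varphi\|_1$, and let $\psi$ be the constant $\|\varphi\|_2^2/\|\varphi\|_1$. Applying \eqref{eq:rankone} to $\varphi/\|\varphi\|_2$, we get a lift with $\|J\psi\|_\infty\leq1$ and $\|PJ\psi-J\varphi\|_2<\varepsilon$.
\end{remark}

\section{Complemented subspaces and duality}\label{sec:duality}
We begin with some elementary observations. The adjoint $J^\ast$ of a lift is a contraction on every $L^p$, and $J^\ast J=I$. We have $\lambda(E,Z)\leq\lambda(E,Z_1)\lambda(Z_1,Z)$ for any space $Z_1$. Moreover, if $S\colon E\to Z$ and $Q\colon Z\to E$ have norms at most $1+\eta$ and $\|QS-I\|\leq\eta<1$, then replacing $Q$ by $(QS)^{-1}Q$ shows that
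\begin{equation}\label{eq:perturb}
\lambda(E,Z)\leq\frac{(1+\eta)^2}{1-\eta}.
\end{equation}

For $1<p<\infty$, Theorem~\ref{thm:complemented} will follow directly from Theorem~\ref{thm:main}. For $p=1$ this would require uniform approximation, so we use the following substitute for Lemma~\ref{lem:progression}. Let $L^1_A$ denote the space of integrable functions with spectrum in $A$. The first part of the proof is the argument of \cite[Sec.~2]{KQSS22} and the second uses Kakutani's estimate for product measures. Finite abelian groups also figure in \cite{MLZ26}, and we claim no priority for this lemma.

\begin{lemma}\label{lem:endpoint}
If $A$ is a non-empty finite subset of $\Z^d$, then $\lambda(L^1_A(\T^d),H^1(\T^\infty))=1$.
\end{lemma}

\begin{proof}
Suppose first that $A\subset\{0,1\}^d$. Let $\ell_1,\ldots,\ell_r$ be the affine functions
\[1-\alpha_j\quad(1\leq j\leq d)\qquad\text{and}\qquad\sum_{j=1}^d(1-2\beta_j)(\alpha_j-\beta_j)-1\quad(\beta\in\{0,1\}^d\setminus A).\]
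For $\alpha$ in $\{0,1\}^d$, the last sum counts the entries in which $\alpha$ and $\beta$ differ. Hence $A$ is the set of $\alpha$ in $\N_0^d$ such that $\ell(\alpha)=(\ell_1(\alpha),\ldots,\ell_r(\alpha))\geq0$. The assignment $z^\alpha\mapsto z^\alpha\zeta^{\ell(\alpha)}$ defines a lift $J$ from $\T^d$ to $\T^{d+r}$. It maps $L^1_A$ into $H^1$, and $J^\ast$ maps $H^1$ into $L^1_A$. This settles the special case.

For general $A$, let $\Gamma$ be the group of points in $\T^d$ whose coordinates are $N$th roots of unity, and let $E$ be the span in $L^1(\Gamma)$ of the characters $s^\xi$ with $\xi$ in $A$. By the convergence of Riemann sums, restriction to $\Gamma$ is an arbitrarily good approximation to an isometry from $L^1_A(\T^d)$ onto $E$ when $N$ is large. So it suffices to prove that $\lambda(E,H^1(\T^\infty))=1$ for each $N$.

Let $\Gamma$ act on $(\T^d)^m$ by $sz=(sz_1,\ldots,sz_m)$. For $\alpha=(\alpha_1,\ldots,\alpha_m)$ in $(\Z^d)^m$, write $[\alpha]=\alpha_1+\cdots+\alpha_m$. Consider
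\[\Phi(z)=c\prod_{l=1}^m\prod_{j=1}^d(1+z_{l,j})=c\sum_{\alpha\in\{0,1\}^{dm}}z^\alpha,\]
where $c>0$ is chosen so that $\|\Phi\|_1=1$. Let $D$ be the set of $z$ such that $|\Phi(z)|>|\Phi(sz)|$ for every $s\neq1$ in $\Gamma$. The sets $sD$ are pairwise disjoint, and
\[\theta:=\int_{D^c}|\Phi(z)|\,dz\leq\sum_{s\neq1}\int|\Phi(z)\Phi(sz)|^{1/2}\,dz=\sum_{s\neq1}\rho_s^m.\]
Here $\rho_s$ is the corresponding integral for $m=1$. We have $\rho_s<1$ by the Cauchy--Schwarz inequality, since for $m=1$ the continuous functions $|\Phi(z)|$ and $|\Phi(sz)|$ have different zero sets. Thus $\theta\to0$ as $m\to\infty$.

Define contractions between $L^1(\Gamma)$ and $L^1(\T^{dm})$ by
\[Sf(z)=\frac1{|\Gamma|}\sum_{s\in\Gamma}f(s)\Phi(\overline sz)\qquad\text{and}\qquad QF(s)=|\Gamma|\int_DF(sz)\frac{\overline{\Phi(z)}}{|\Phi(z)|}\,dz.\]
The matrix of $QS$ has diagonal entries $1-\theta$, and its other entries have modulus at most $\theta$. Hence $QS\to I$ as $m\to\infty$. Furthermore,
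\[Sf(z)=c\sum_{\alpha\in\{0,1\}^{dm}}\widehat f([\alpha])z^\alpha,\]
and $Q$ sends $z^\alpha$ to a multiple of the character $s^{[\alpha]}$. Let $A'$ be the set of $\alpha$ in $\{0,1\}^{dm}$ for which $[\alpha]$ is congruent modulo $N$ to an element of $A$. Then $S$ maps $E$ into $L^1_{A'}$ and $Q$ maps $L^1_{A'}$ into $E$. We conclude by \eqref{eq:perturb} and the special case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complemented}]
Approximating a basis of $E$ by simple functions, we may assume that $E$ is a subspace of $L^p(\Omega)$ for a finite probability space $\Omega$. Below, the implied constants depend on $\Omega$, on $p$ and on the chosen orthonormal basis, but not on $\varepsilon$.

Let $1<p<\infty$ and let $q$ be the conjugate exponent. Choose an orthonormal basis $f_1,\ldots,f_n$ of $L^2(\Omega)$ such that $f_1,\ldots,f_k$ span $E$, and apply Theorem~\ref{thm:main} with the exponent $\max(p,q)$. Let $S$ be the linear map with $Sf_j=F_j$. Then $\|S-J\|=O(\varepsilon)$ both on $L^p$ and on $L^q$. As operators between $L^p$ spaces, $S$ and $S^\ast$ therefore have norms $1+O(\varepsilon)$, and $\|S^\ast S-I\|=O(\varepsilon)$. The operator $S$ maps $E$ into $H^p(\T^\infty)$. If $F$ is in $H^p(\T^\infty)$ and $j>k$, then $\langle S^\ast F,f_j\rangle=\langle F,F_j\rangle=0$, so $S^\ast$ maps $H^p(\T^\infty)$ into $E$. The result follows from \eqref{eq:perturb}.

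Let $p=1$. This time we order the basis so that $f_{k+1},\ldots,f_n$ span $E$, and we apply Lemma~\ref{lem:separation}. Let $A$ be the union of the sets $\spec F_j$ for $j>k$, and define $S\colon E\to L^1_A$ by $Sf_j=F_j$. By \eqref{eq:disjoint}, the spectrum of $Jf_i$ does not meet $A$ when $i\leq k$. Hence the contraction $J^\ast$ maps $L^1_A$ into $E$. Since $\|S-J|_E\|=O(\varepsilon)$, we get $\lambda(E,L^1_A)=1+O(\varepsilon)$ from \eqref{eq:perturb}. Lemma~\ref{lem:endpoint} completes the proof.
\end{proof}

For the corollary we need the following classical facts (see \cite{AK06}). The space $\ell^s$ embeds into $L^p$ when $1\leq p\leq s\leq2$. If $2<r<\infty$ and the spaces $\ell^r_n$ embed uniformly into $L^q$ for some $1\leq q<\infty$, then $q=r$. Finally, $L^q$ has type $2$ for $2\leq q<\infty$, while the type $2$ constants of $\ell^r_n$ are unbounded when $r<2$.

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
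Suppose that $(H^p(\T^\infty))^\ast$ is isomorphic to $H^q(\T^\infty)$. If $p<2$, then Theorem~\ref{thm:complemented} shows that the spaces $\ell^s_n$ are uniformly complemented in $H^p(\T^\infty)$ for each $p<s<2$. By duality, the spaces $\ell^r_n$ embed uniformly into $L^q$ for a whole interval of exponents $r>2$, which is impossible. Thus $p\geq2$. In particular, $H^p(\T^\infty)$ is reflexive and hence isomorphic to $(H^q(\T^\infty))^\ast$, so $q\geq2$ by the same argument. It follows that $(H^p(\T^\infty))^\ast$ has type $2$. By Theorem~\ref{thm:complemented} it contains the duals of $\ell^p_n$ uniformly, so $p=2$. By symmetry, $q=2$. The converse is clear.
\end{proof}

\begin{remark}
Theorem~\ref{thm:complemented} is a finite-dimensional statement. We do not know if every subspace of $L^p$ with the approximation property is isomorphic to a complemented subspace of $H^p(\T^\infty)$ when $1<p<\infty$ and $p\neq2$.
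\end{remark}

\end{document}
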